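# Higher Rank Catalan Polynomials, Wild Ramification, and a Counting Conjecture of Deligne

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne conjectured that the number of Frobenius-fixed irreducible $\ell$-adic local systems on a curve over a finite field, with prescribed local monodromy, obeys a formula of Lefschetz type. We prove this in every rank, genus and characteristic when the monodromy at one rational point is irreducible with Swan conductor prime to the rank. The monodromy at the other points is arbitrary. Using affine compositions and their $\mathtt{dinv}$ statistic, we compute the number of such local systems as a sum over rational Dyck paths.

## 1. Introduction

In 1981 Drinfeld [Dr] counted the irreducible rank two $\ell$-adic local systems on a projective curve over $\overline{\mathbb F}_q$ that are fixed by a power of Frobenius. His answer looks like the point count of a variety, although no such variety is in sight. Deligne [De] conjectured that this persists in all ranks and in the presence of ramification. Most of the progress since then concerns tame ramification.

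This paper treats a large wildly ramified case with a tool from $(q,t)$-Catalan combinatorics. González, Simental and Vazirani [GSV] encode semistandard parking functions as *affine compositions*, and read $\mathtt{dinv}$ from their inversions of bounded height. We show that these objects index the double cosets that carry certain wildly ramified automorphic forms on the projective line. We then carry that computation to an arbitrary curve.

### 1.1. Deligne's conjecture

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$. Let $P(z)$ be the numerator of its zeta function, and let $S$ be a finite set of closed points. Fix a prime $\ell\nmid q$. At each geometric point $x$ of $S$, choose an $n$-dimensional $\overline{\mathbb Q}_\ell$-representation $R_x$ of the inertia group, so that the family $R=(R_x)$ is Frobenius-stable up to isomorphism.

Frobenius permutes the isomorphism classes of irreducible local systems on $(C\setminus S)_{\overline{\mathbb F}_q}$ with local monodromy $R$. Let $N_k(R)$ be the number of classes fixed by its $k$-th power. A **Lefschetz function** is a finite sum $k\mapsto\sum_\alpha n_\alpha\alpha^k$, with $n_\alpha\in\mathbb Z$ and each $\alpha$ a $q$-Weil number. Deligne's conjecture predicts that $N_k(R)$ is one. We work under the following hypothesis.

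> **(H)** There is a point $\infty\in S$, rational over $\mathbb F_q$, such that $R_\infty$ is irreducible and its Swan conductor $m\ge1$ is prime to $n$.

**Theorem 1.1** (Thm. 6.2). *Under* (H), *both $N_k(R)$ and $N_k(R)/|\mathrm{Pic}^0_C(\mathbb F_{q^k})|$ are Lefschetz functions of $k$.*

The characteristic may divide $n$, and nothing is assumed at the other points of $S$. We do not prove the conjecture without (H).

The conjecture was proved by Deligne and Flicker [DF] for principal unipotent monodromy at two or more places, and by Flicker [Fl] in rank two with one such place. Yu proved it in the unramified case [Yu1], the tame rank two case [Yu2], and the generic tame case [Yu3]. When two places carry discrete series, only central elements contribute to the trace formula, as in [DF] and in the work of Gross [Gr] on simple supercuspidals. With one such place, every unipotent class can contribute. To our knowledge this case was open in general rank and genus.

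### 1.2. A Dyck path formula

An **$(n,m)$-Dyck path** is a sequence of integers $D=(0=d_1\le\dots\le d_n)$ with $d_i\le(i-1)m/n$. The $d_i$ are the abscissae of its vertical steps. Its area is
$$\mathtt{area}(D)=\sum_i\big(\lfloor(i-1)m/n\rfloor-d_i\big).$$
Its shape $\mathrm{sh}(D)$ is the partition of $n$ formed by the lengths of its vertical runs.

By local class field theory, $\det R_v$ gives a character of $\mathcal O_v^\times$ for each $v\in S$. Call $R$ **balanced** if the product of these characters is trivial on $\mathbb F_q^\times$. Norms between finite fields are surjective, so this condition is unchanged by extending $\mathbb F_q$.

Each inertial type $R'$ at $v$ has a Plancherel mass $\mathrm{pl}_v(R')$, given explicitly in §4.1. Introduce symbols with $y_v^{R'}y_v^{R''}=y_v^{R'\oplus R''}$, and write $(q;q)_h=\prod_{i=1}^h(1-q^i)$. Put
$$A_h=\prod_{j=0}^{h-1}P(q^j),\qquad \Phi(u)=\sum_{h\ge0}\frac{(-u)^hA_h}{(q;q)_h}\prod_{v\in S\setminus\{\infty\}}\Big(\sum_{\operatorname{rk}R'=h}\mathrm{pl}_v(R')\,y_v^{R'}\Big).$$
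Define $B_j$ by $\sum_jB_ju^j=\Phi(qu)/\Phi(u)$.

**Theorem 1.2** (Thm. 5.3). *Assume* (H). *If $R$ is not balanced, then $N_1(R)=0$. Otherwise $N_1(R)$ is the coefficient of $\prod_{v\ne\infty}y_v^{R_v}$ in*
$$\sum_Dq^{\mathtt{area}(D)}\prod_iB_{\mathrm{sh}(D)_i},$$
*where $D$ runs over the $(n,m)$-Dyck paths.*

For example, on $\mathbb G_m$ with unipotent monodromy of Jordan type $\nu$ at $0$, the answer is the area generating function of the Dyck paths of shape $\nu$ (Corollary 5.4).

### 1.3. Sources of the method

Affine compositions come from [GSV], which builds on Hikita [Hi] and Gorsky–Mazin–Vazirani [GMV]. Counting bundles with a nilpotent endomorphism by generic Jordan type is due to Schiffmann [Sc]. Proposition 3.1 is a version, for arbitrary local test functions, of Mellit's factorization theorem [Me1]. Its proof uses his idea of holding the kernel fixed.

Two related appearances of this combinatorics should be mentioned. Kivinen and Tsai [KT] found the same Dyck path sums in the Shalika germs of tame elements. Bezrukavnikov, Boixeda Alvarez, McBreen and Yun [BBMY] relate homogeneous affine Springer fibers to wild Higgs bundles on $\mathbb P^1$.

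### 1.4. Structure of the paper

In §2 we recall the combinatorics. In §3 we factor counts of bundles into local terms and compare an arbitrary curve with $\mathbb P^1$. In §4 we construct the local test functions. Theorem 1.2 is proved in §5, and Theorem 1.1 in §6.

## 2. Affine compositions and symmetric functions

From now on $m,n$ are coprime and $\delta=(m-1)(n-1)/2$. We write $\Lambda_n$ for the symmetric functions of degree $n$. We write $\omega$ for the involution exchanging $e_j$ and $h_j$, and $\langle\,,\rangle$ for the Hall pairing.

### 2.1. Affine compositions

Fix $r\ge n$, and consider functions $f:\mathbb Z\to\mathbb Z$ with $f(i+n)=f(i)+r$. The set $f^{-1}[1,r]$ meets each residue class modulo $n$ once. We call $f$ an **affine composition** if the sum of this set is $n(n+1)/2$. Each $f$ has exactly one translate $f(\cdot-s)$ that is an affine composition.

The weight of $f$ is $\mathbf w(f)=(|f^{-1}(1)|,\dots,|f^{-1}(r)|)$. We call $f$ **$m$-stable** if $f(i+m)\ge f(i)$ for all $i$, and set
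$$\mathtt{codinv}(f)=\#\{(i,j):1\le i\le n,\ i<j\le i+m,\ f(i)>f(j)\}.$$
Weight, stability and $\mathtt{codinv}$ are invariant under translation.

**Theorem 2.1** ([GSV], [Me2]). *There are finitely many $m$-stable affine compositions, and*
$$\sum_fq^{\delta-\mathtt{codinv}(f)}x^{\mathbf w(f)}=\sum_Dq^{\mathtt{area}(D)}h_{\mathrm{sh}(D)}(x_1,\dots,x_r).$$

Indeed, by [GSV, §2.4 and Appendix A], the left side is the higher rank Catalan polynomial $C^{(r)}_{(n,m)}(x;1,q)$. The right side is $C^{(r)}_{(n,m)}(x;q,1)$ by definition. By [GSV, §2.6] this polynomial is a truncation of the Hikita polynomial, which is $(q,t)$-symmetric by the rational shuffle theorem [Me2].

### 2.2. Counting flags

For a nilpotent operator $\theta$ on $\mathbb F_q^h$, let
$$\mathfrak h(\theta)=\sum_{\mathbf w}x^{\mathbf w}\,\#\{\theta\text{-stable flags with successive quotients of dimensions }\mathbf w\}.$$
This is a modified Hall–Littlewood function. We use three standard facts ([Ma, Ch. II–III], [Me1, §2]).

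* **(a)** The coefficient of $x^{\mathbf w}$ in $\omega\mathfrak h(\theta)$ is $q^{\sum_b\binom{w_b}2}$ times the number of those flags on whose quotients $\theta$ acts by zero.
* **(b)** The average of $\mathfrak h\begin{pmatrix}\theta'&Y\\0&\theta''\end{pmatrix}$ over all $Y$ is $\mathfrak h(\theta')\mathfrak h(\theta'')$.
* **(c)** Let $H_h=\mathfrak h(0)$ in rank $h$, and let $\mathcal H(u)=\sum_hH_hu^h/(q;q)_h$. Then $\sum_je_ju^j=\mathcal H(-qu)/\mathcal H(-u)$.

By (c), the products $H_\lambda=\prod_iH_{\lambda_i}$ form a basis of $\Lambda_n$. Define $\gamma_\lambda(q)$ by
$$\sum_Dq^{\mathtt{area}(D)}e_{\mathrm{sh}(D)}=\sum_{\lambda\vdash n}\gamma_\lambda(q)H_\lambda.\tag{2.1}$$
Again by (c), the functions $\gamma_\lambda(Q)$ lie in the ring
$$\mathcal B=\mathbb Z\big[Q^{\pm1},\ (1-Q^a)^{-1}:a\ge1\big].$$

## 3. Bundles with a nilpotent endomorphism

In this section we show that a weighted count of bundles with a nilpotent endomorphism is determined by local factors and by the zeta function of the curve.

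### 3.1. Generating series

Call a vector bundle on $C$ **tight** if its consecutive Harder–Narasimhan slopes differ by at most $2g$. There are finitely many tight bundles of each rank and degree. Twisting by $\mathcal O(\infty)$ shows that their number is periodic in the degree.

Suppose all slopes of $E'$ exceed all slopes of $E''$ by more than $2g$. We then say that the two bundles are **separated**. In this case $\mathrm{Hom}(E',E'')=0$. Serre duality shows that $\mathrm{Ext}^1(E'',E')=0$, and that $\mathrm{Hom}(E'',E')$ surjects onto the linear maps between the fibers at $\infty$. Hence every bundle is uniquely a direct sum of pairwise separated tight bundles.

A nilpotent endomorphism $\theta$ of a rank $n$ bundle $E$ has **generic type** $\lambda$ if $\ker\theta^i$ has rank $\lambda_1+\dots+\lambda_i$ for every $i$. A **test function** at a place $v$ is a locally constant function on the nilpotent matrices in $M_n(\mathcal O_v)$ that is invariant under conjugation by $K_v=\mathrm{GL}_n(\mathcal O_v)$. It may take values in $\Lambda_n$. For test functions $\varphi=(\varphi_v)$, almost all equal to $1$, put
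$$\Omega^C_\lambda(\varphi;t)=\sum_{\substack{(E,\theta)\text{ of generic type }\lambda\\H^0(E)=0}}\frac{t^{-\chi(E)}\prod_v\varphi_v(\theta)}{|\mathrm{Aut}(E,\theta)|},\qquad \Omega^C(\varphi;t)=\sum_{\lambda\vdash n}\Omega_\lambda^C(\varphi;t).$$
We omit $\varphi$ when all $\varphi_v=1$.

The decomposition into tight bundles shows that the number of $E$ with $H^0(E)=0$ and $-\chi(E)=d$ is finite and grows polynomially in $d$. The ratio of the number of nilpotent endomorphisms of $E$ to $|\mathrm{Aut}\,E|$ is bounded, because it can be computed in the semisimple quotient of $\mathrm{End}\,E$. So the series converge absolutely for $0<t<1$. All limits below are taken as $t\to1^-$.

### 3.2. Local factors

Let $\mathfrak n_\lambda$ be the space of strictly block upper triangular matrices with block sizes $\lambda$. Write $[\varphi]_\lambda$ for the average of $\varphi$ over $\mathfrak n_\lambda(\mathcal O_v)$.

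**Proposition 3.1.** *There are linear functionals $\varphi\mapsto c_\lambda(\varphi;t)$ on test functions, depending only on the local field, such that*
$$\Omega^C_\lambda(\varphi;t)=\Omega^C_\lambda(t)\prod_vc_\lambda(\varphi_v;t^{\deg v}),\qquad \lim c_\lambda(\varphi;t)=[\varphi]_\lambda.$$

*Proof.* We remove one place $v$ at a time. Let $F_v$ be its local field, and fix a nilpotent Jordan matrix $\theta_0$ of type $\lambda$. Let $Z\subset\mathrm{GL}_n(F_v)$ be its centralizer, and put $W=\ker\theta_0$ and $W_0=W\cap\mathcal O_v^n$.

The image of $Z$ in $\mathrm{GL}(W)$ is the parabolic subgroup preserving the subspaces $W\cap\operatorname{im}\theta_0^i$. Thus $Z$ is transitive on the lattices in $W$. The stabilizer $Z^\circ$ of $W_0$ is open in $Z$. Its elements have unit determinant, since that determinant is a product of powers of the determinants on the graded pieces of $W$.

Let $\mathcal X$ be the set of $\theta_0$-stable lattices $M\subset F_v^n$ with $M\cap W=W_0$. Let $e(M)\in\mathbb Z$ be the relative length of $\mathcal O_v^n$ over $M$. It is $Z^\circ$-invariant. Fix a Haar measure on $Z$ and set
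$$I(\varphi;t)=\sum_{M\in Z^\circ\backslash\mathcal X}\frac{\varphi(\theta_0|_M)\,t^{e(M)}}{\mathrm{vol}(\mathrm{Stab}_ZM)}.$$

Group the pairs $(E,\theta)$ by the isomorphism class of the datum $\xi$ that consists of their restriction to $C\setminus\{v\}$ and of the bundle $\ker\theta$ on all of $C$. The test functions at the other places depend only on $\xi$. So does the condition $H^0(E)=0$. Indeed, $\theta$ is nilpotent on $H^0(E)$, so this condition is equivalent to $H^0(\ker\theta)=0$.

Fix a $\xi$ satisfying the condition. Identify its completion at $v$ with $(F_v^n,\theta_0)$ so that the kernel lattice becomes $W_0$. The pairs over $\xi$ then form the groupoid $\Gamma\backslash\mathcal X$, where $\Gamma=\mathrm{Aut}(\xi)$ is discrete in $Z^\circ$. On this groupoid, $-\chi(E)=d_\xi+e(M)\deg v$ for a constant $d_\xi$.

By §3.1, $e$ is bounded below on $\mathcal X$, and each value of $e$ occurs on finitely many $\Gamma$-orbits. In particular each $Z^\circ$-orbit contains finitely many $\Gamma$-orbits, so $\Gamma$ is cocompact in $Z^\circ$. Summing over the $\Gamma$-orbits inside each $Z^\circ$-orbit, we find that $\xi$ contributes
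$$\mathrm{vol}(\Gamma\backslash Z^\circ)\,t^{d_\xi}\,I(\varphi_v;t^{\deg v})$$
times the factors from the other places. This proves the product formula, with $c_\lambda(\varphi;t)=I(\varphi;t)/I(1;t)$.

By transitivity, $Z^\circ\backslash\mathcal X$ is the set of $Z$-orbits of all $\theta_0$-stable lattices. Therefore $I(\varphi;1)$ is the orbital integral at $\theta_0$ of $\varphi$, extended by zero. Howe's formula [Ho] says that, on $K_v$-invariant functions, this orbital integral is a positive constant times $\int_{\mathfrak n_\lambda(F_v)}\varphi$. So the series converges absolutely at $t=1$, and Abel's theorem gives the limit. ∎

At a rational point, we regard $\mathfrak h$ as a test function through reduction modulo the maximal ideal. By (b),
$$\lim c_\lambda(\mathfrak h;t)=H_\lambda.\tag{3.1}$$
Thus the $c_\lambda(\mathfrak h;t)$ form a basis of $\Lambda_n$ for $t$ close to $1$.

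### 3.3. Changing the curve

**Proposition 3.2.** *We have $\lim\Omega^C_\lambda(t)/\Omega^{\mathbb P^1}_\lambda(t)=\prod_iA_{\lambda_i}$.*

*Proof.* For $t$ close to $1$, define a linear functional $T_t$ on each $\Lambda_n$ by
$$T_t\big(c_\lambda(\mathfrak h;t)\big)=\Omega^C_\lambda(t)/\Omega^{\mathbb P^1}_\lambda(t).$$
We show that $T_t$ converges to a ring homomorphism. For a partition $\mu$ of $n$ with $l$ parts, let $\varphi_\mu=\langle\mathfrak h,p_\mu\rangle$, placed at $\infty$. Proposition 3.1 gives
$$\Omega^C(\varphi_\mu;t)=T_t\big(\Omega^{\mathbb P^1}(\varphi_\mu\text{ at }\infty,\ \mathfrak h\text{ at }0;\,t)\big).\tag{3.2}$$

*The right side.* By the Birkhoff decomposition, a bundle on $\mathbb P^1$ with flags at $0$ and $\infty$ is uniquely a sum of line bundles with flags. Those without sections are the $\mathcal O(-a-1)$ with $a\ge0$, each placed in one step of each flag.

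There are $q^{j^2-j}$ nilpotent $j\times j$ matrices. Hence a line bundle of weight $u$ contributes
$$\sum_j\frac{q^{j^2-j}u^j}{|\mathrm{GL}_j(\mathbb F_q)|}=\exp\sum_{k\ge1}\frac{u^k}{k(q^k-1)}.$$
With $\mathfrak h$ at both points, in variables $x$ and $x'$, the sum over all ranks is therefore
$$\exp\sum_{k\ge1}\frac{p_k(x)\,p_k(x')}{k(q^k-1)(1-t^k)}.$$
So the right side of (3.2) equals $T_t(p_\mu)\big/\prod_i(q^{\mu_i}-1)(1-t^{\mu_i})$.

*The left side.* Put $s(E)=|\mathrm{Aut}\,E|^{-1}\sum_\theta\mathfrak h(\theta(\infty))$, where $\theta$ runs over the nilpotent endomorphisms of $E$. Write $E=E_1\oplus\dots\oplus E_j$ with pairwise separated tight summands. Then $\mathrm{End}\,E$ is block triangular, and the values at $\infty$ of its off-diagonal blocks are uniformly distributed. By (b), $s(E)=\prod_is(E_i)$.

The power sums are primitive, so $\langle s(E),p_\mu\rangle=0$ if $j>l$. The bundles with $j<l$ contribute $O((1-t)^{1-l})$ in total.

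The bundles with $j=l$ contribute a sum over tuples $(E_1,\dots,E_l)$ of pairwise separated tight bundles without sections, with $\operatorname{rk}E_i=\mu_i$. The summand is $\prod_it^{-\chi(E_i)}\langle s(E_i),p_{\mu_i}\rangle$. Dropping the separation condition changes this sum by $O((1-t)^{1-l})$.

A tight bundle of sufficiently negative degree has no sections, and $s(E)$ is invariant under twisting. Hence there are constants $b_h$, depending only on $C$ and $h$, with
$$\lim(1-t)^l\,\Omega^C(\varphi_\mu;t)=\prod_ib_{\mu_i}.$$

*Conclusion.* Comparing the two sides gives $\lim T_t(p_\mu)=\prod_i\mu_i(q^{\mu_i}-1)b_{\mu_i}$. So $T=\lim T_t$ exists and is multiplicative. By (3.1), the limit in the proposition is $\prod_iT(H_{\lambda_i})$.

It remains to treat $\lambda=(h)$, where $\theta=0$. Siegel's formula [HN] states that, in each degree,
$$\sum_{\operatorname{rk}E=h}\frac1{|\mathrm{Aut}\,E|}=\frac{P(1)}{q-1}\,q^{(h^2-1)(g-1)}\,\zeta_C(2)\cdots\zeta_C(h).$$
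As the degree tends to $-\infty$, the bundles with sections form a tail of this convergent sum. So the displayed number equals $\lim(1-t)\Omega^C_{(h)}(t)$. Dividing by its value for $\mathbb P^1$ gives $q^{g(h^2-1)}P(1)\prod_{j=2}^hP(q^{-j})$. This is $A_h$, by the functional equation $P(q^{-j})=q^{g(1-2j)}P(q^{j-1})$. ∎

## 4. Test functions for local monodromy

We now attach a test function to each $R_v$. Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, and normalize Haar measure by $\mathrm{vol}(K_v)=1$.

### 4.1. Arbitrary monodromy

An **inertial type** at $v$ is an isomorphism class of $\ell$-adic representations of inertia that extend to the Weil group. It records the monodromy operator as well. The local Langlands correspondence [LRS] assigns an inertial type to each irreducible representation of $\mathrm{GL}_n(F_v)$.

**Theorem 4.1** (Schneider–Zink [SZ, §6]). *For each inertial type $R'$ of rank $n$, there is a virtual representation $\sigma_{R'}$ of $K_v$ with the following property. For every irreducible tempered $\pi$, the multiplicity $\dim\mathrm{Hom}_{K_v}(\sigma_{R'},\pi)$ is $1$ if $\pi$ has type $R'$, and $0$ otherwise. Scalars act on the constituents of $\sigma_{R'}$ through $\det R'$.*

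This form of the statement is obtained by inverting the unitriangular multiplicity matrix in [SZ].

Let $\mathrm{pl}_v(R')$ be the Plancherel measure of the set of tempered representations of type $R'$. Put $\varphi_{R'}(\theta)=\operatorname{tr}\sigma_{R'}(1+\theta)$.

**Lemma 4.2.** *We have*
$$[\varphi_{R'}]_\lambda=\sum\prod_i\mathrm{pl}_v(R'_i),$$
*summed over the sequences of inertial types $(R'_i)$ with $\operatorname{rk}R'_i=\lambda_i$ and $\bigoplus_iR'_i\cong R'$.*

*Proof.* Let $f$ be the complex conjugate of the character of $\sigma_{R'}$, extended by zero outside $K_v$. Let $f^L$ be its constant term to the Levi subgroup $L=\prod_i\mathrm{GL}_{\lambda_i}$. Then $f^L(1)$ is the complex conjugate of $[\varphi_{R'}]_\lambda$.

For a tempered irreducible representation $\tau$ of $L$, we have $\operatorname{tr}\tau(f^L)=\operatorname{tr}(\mathrm{Ind}\,\tau)(f)$. The induced representation is irreducible and tempered, and its type is the sum of the types of the factors of $\tau$. Apply Theorem 4.1 and the Plancherel formula for $L$. ∎

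The masses are known explicitly. Define $\mathrm{pl}_\nu(Q)\in\mathbb Z[Q]$ by
$$H_h=\sum_{\nu\vdash h}\mathrm{pl}_\nu(q)\,e_\nu.\tag{4.1}$$
Then $\mathrm{pl}_\nu(q_v)$ is the mass of the unipotent type with Jordan blocks $\nu$. To see this, apply the Plancherel formula to the idempotent of the parahoric subgroup of type $\mathbf w$. A tempered representation of type $\nu$ has $\langle e_\nu,h_{\mathbf w}\rangle$ independent fixed vectors under this subgroup. The index of the subgroup in $K_v$ is the $q_v$-multinomial coefficient.

In general, write $R'=\bigoplus_\tau\tau\otimes U_\tau$, with the $\tau$ distinct and irreducible, and $U_\tau$ unipotent of Jordan type $\nu_\tau$. Frobenius permutes the $\tau$. Put
$$G_h(Q)=\prod_{i=1}^h(1-Q^{-i}),\qquad a(R')=\mathrm{Sw}(\mathrm{End}\,R')+n^2-\sum_\tau|\nu_\tau|^2.$$
The explicit Plancherel formula for $\mathrm{GL}_n$ ([AP]; see [HII] for its expression by $\gamma$-factors) gives
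$$\mathrm{pl}_v(R')=q_v^{a(R')/2}\,G_n(q_v)\prod_O\frac{\mathrm{pl}_{\nu_O}(q_v^{|O|})}{G_{|\nu_O|}(q_v^{|O|})},\tag{4.2}$$
where $O$ runs over the Frobenius orbits of the $\tau$.

To read (4.2) from that formula, give $K_v$ volume $G_n(q_v)$. The Plancherel density is then the regularized absolute value of the adjoint $\gamma$-factor at $0$. The ramified part of the adjoint representation contributes $q_v^{a(R')/2}$. The remaining part contributes, for each $O$, the unipotent density of $\mathrm{GL}_{|\nu_O|}$ over the unramified extension of degree $|O|$.

### 4.2. The point $\infty$

Write $\mathcal O_\infty=\mathbb F_q[[\epsilon]]$. Extend the standard basis of $F_\infty^n$ to vectors $b_i$, for $i\in\mathbb Z$, by $b_{i-n}=\epsilon b_i$. Operators then have periodic matrices $(\theta_{ij})_{i,j\in\mathbb Z}$ over $\mathbb F_q$.

Let $\mathfrak P^a$ consist of the operators with $\theta_{ij}=0$ whenever $j-i<a$. The unit group $I$ of $\mathfrak P^0$ is the Iwahori subgroup. Put $U^a=1+\mathfrak P^a$ for $a\ge1$, and put $J=\mathcal O_\infty^\times U^1$. Then $[I:J]=(q-1)^{n-1}$.

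Fix an additive character $\psi$ of $F_\infty$ that is trivial on $\epsilon\mathcal O_\infty$ but not on $\mathcal O_\infty$. Call $\beta\in\mathfrak P^{-m}$ **generic** if all entries $\beta_{i+m,i}$ are nonzero. Such a $\beta$ defines the character $\psi_\beta(1+\theta)=\psi(\operatorname{tr}\beta\theta)$ of $U^m/U^{m+1}$.

**Theorem 4.3** (Carayol [Ca], Bushnell–Kutzko [BK]). *Under* (H), *the irreducible representations of type $R_\infty$ are the unramified twists of one supercuspidal representation. There are a generic $\beta$ and an irreducible representation $\rho$ of $J$ such that:*

* *$\dim\rho=q^\delta$, and $U^m$ acts on $\rho$ by $\psi_\beta$;*
* *$\rho$ occurs once in each irreducible representation of type $R_\infty$, and occurs in no other.*

Here $\rho$ is induced from the maximal simple type attached to the minimal stratum $\beta$. We have also used that the local correspondence preserves conductors.

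The next lemma shows that, on unipotent elements, the character of $\rho$ depends only on $\psi_\beta$.

**Lemma 4.4.** *If $u\in J$ is unipotent and $u\notin U^m$, then $\operatorname{tr}\rho(u)=0$.*

*Proof.* We have $u=1+\theta$ with $\theta\in\mathfrak P^a\setminus\mathfrak P^{a+1}$ and $1\le a<m$. For $z\in\mathfrak P^{m-a}$,
$$(1+z)\,u\,(1+z)^{-1}\equiv u\,(1+[z,\theta])\pmod{U^{m+1}}.$$
Hence $\operatorname{tr}\rho(u)=\psi(\operatorname{tr}z[\theta,\beta])\operatorname{tr}\rho(u)$.

Suppose the trace is nonzero. Then $[\theta,\beta]\in\mathfrak P^{a-m+1}$, which says that
$$\theta_{i,i+a}\,\beta_{i+a,\,i+a-m}=\beta_{i,\,i-m}\,\theta_{i-m,\,i-m+a}\qquad\text{for all }i.$$
Since $\beta$ is generic and $m$ generates $\mathbb Z/n$, the entries $\theta_{i,i+a}$ are either all zero or all nonzero. They are not all zero, so $\theta$ is invertible. This contradicts nilpotence. ∎

Let $\varphi_\infty(\theta)$ be the trace of $1+\theta$ on $\mathrm{Ind}_J^{K_\infty}\rho$. By Lemma 4.4, it is a sum over the complete flags modulo $\epsilon$. In a basis adapted to the flag, the summand is
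$$q^\delta\,\mathbf 1[\theta\in\mathfrak P^m]\sum_{\kappa\in I/J}\psi_{\kappa\beta\kappa^{-1}}(1+\theta).\tag{4.3}$$
Every $\kappa\beta\kappa^{-1}$ is generic.

## 5. The Dyck path formula

We first compute the local factors of $\varphi_\infty$ by working on $\mathbb P^1$, where affine compositions appear. We then apply them to $C$.

### 5.1. The projective line

**Proposition 5.1.** *For each $\lambda\vdash n$,*
$$\lim\,(q-1)(1-t)\,\Omega^{\mathbb P^1}_\lambda(t)\,c_\lambda(\varphi_\infty;t)=\gamma_\lambda(q).$$

*Proof.* We compute the series $\Omega^{\mathbb P^1}$ with $\varphi_\infty$ at $\infty$ and $\omega\mathfrak h$ at $0$, in the variables $x_1,\dots,x_r$. By (4.3) and (a), it is a sum over bundles with a complete flag at $\infty$ and an $r$-step flag at $0$.

By the Birkhoff decomposition, such flagged bundles correspond bijectively to the functions $f$ with $f(i+n)=f(i)+r$. Explicitly, the generic fiber is spanned by the $b_i$, and $\epsilon^{-1}$ is the coordinate at $0$. The chain of lattices at $\infty$ is spanned by the sets $\{b_i:i\le a\}$. The chain at $0$ is spanned by the sets $\{b_i:f(i)\ge a\}$.

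The bundle $E_f$ uses the lattices $\{i\le n\}$ and $\{f(i)\ge1\}$, and its flag at $0$ has type $\mathbf w=\mathbf w(f)$. It has degree zero exactly when $f$ is an affine composition. Replacing $f$ by $f(\cdot-1)$ lowers the degree by one.

In what follows, pairs $(i,j)$ are taken modulo translation by $(n,n)$. The endomorphisms of the flagged bundle have as a basis the matrix units $(i,j)$ with $i\le j$ and $f(i)\ge f(j)$. Let $\mathrm{inv}(f)$ be the number of pairs $i<j$ with $f(i)>f(j)$. Then the automorphism group has order
$$(q-1)^n\,q^{\mathrm{inv}(f)+\sum_b\binom{w_b}2}.$$

The endomorphisms $\theta$ to be summed lie in $\mathfrak P^m$ at $\infty$ and vanish on the quotients of the flag at $0$. They form a vector space $V_f$, with basis the pairs satisfying
$$j-i\ge m,\qquad f(i)>f(j).$$
All of them are nilpotent, since their characteristic polynomials are constant and equal $T^n$ at $\infty$.

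A generic character is trivial on $V_f$ exactly when no pair $(i,i+m)$ belongs to this basis. This says precisely that $f$ is $m$-stable. Every other $f$ therefore contributes zero. For an $m$-stable $f$ we have $\dim V_f=\mathrm{inv}(f)-\mathtt{codinv}(f)$, and $f$ contributes
$$\frac{q^\delta\,(q-1)^{n-1}\,q^{\sum_b\binom{w_b}2}\,q^{\dim V_f}}{(q-1)^n\,q^{\mathrm{inv}(f)+\sum_b\binom{w_b}2}}\;x^{\mathbf w}\,t^{-\chi(E_f)}=\frac{q^{\delta-\mathtt{codinv}(f)}}{q-1}\;x^{\mathbf w}\,t^{-\chi(E_f)}.$$

The space $H^0(E_f)$ is spanned by the $b_i$ with $i\le n$ and $f(i)\ge1$. So it vanishes for all sufficiently distant translates $f(\cdot-s)$, $s>0$, of the finitely many stable affine compositions. Consequently, for large $d$, the coefficient of $t^d$ in $(q-1)\Omega^{\mathbb P^1}$ is the left side of Theorem 2.1.

Apply that theorem, then $\omega$, then Proposition 3.1. We obtain
$$\lim\,(q-1)(1-t)\sum_\lambda\Omega^{\mathbb P^1}_\lambda(t)\,c_\lambda(\varphi_\infty;t)\,c_\lambda(\mathfrak h;t)=\sum_Dq^{\mathtt{area}(D)}e_{\mathrm{sh}(D)}.$$
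Since $r\ge n$, this is an identity in $\Lambda_n$. By (3.1) the basis $c_\lambda(\mathfrak h;t)$ converges to the basis $H_\lambda$, so (2.1) finishes the proof. ∎

### 5.2. Automorphic forms

Let $\varphi$ consist of $\varphi_\infty$, of the $\varphi_{R_v}$ for the other $v\in S$, and of $1$ at all remaining places.

**Proposition 5.2.** *If $R$ is not balanced, then $N_1(R)=0$. If it is balanced, then*
$$N_1(R)=\lim\,(q-1)(1-t)\,\Omega^C(\varphi;t).$$

*Proof.* A Frobenius-fixed irreducible local system has a Weil structure, unique up to a constant twist. Conversely, a Weil local system with monodromy $R$ is geometrically irreducible, because $R_\infty$ is irreducible.

We use Lafforgue's theorem [La], including temperedness and compatibility with the local correspondence. It shows that $N_1(R)$ is the number of cuspidal representations $\pi$ of $\mathrm{GL}_n(\mathbb A)$ that have type $R_v$ at each $v\in S$ and are unramified elsewhere, counted up to twists by characters $s^{\deg\det}$.

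View $\epsilon$ as a central idele at $\infty$. No nontrivial twist fixes $\pi_\infty$, since its parameter is irreducible on inertia. So each twist class has exactly $n$ members on which $\epsilon$ acts trivially.

Let $\mathcal A$ be the space of smooth functions on $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(\mathbb A)/\epsilon^{\mathbb Z}$, where $F=\mathbb F_q(C)$. Let $\Sigma$ be the virtual representation $\rho\otimes\bigotimes_v\sigma_{R_v}$ of $J\times\prod_{v\ne\infty}K_v$, with trivial factors outside $S$.

The $\rho$-isotypic vectors of $\mathcal A$ generate a representation at $\infty$ whose irreducible subquotients are all supercuspidal. Their constant terms therefore vanish, so they are cusp forms. Cusp forms of a fixed level span a finite-dimensional space. Multiplicity one and Theorems 4.1 and 4.3 now give
$$\dim\mathrm{Hom}(\Sigma,\mathcal A)=nN_1(R).$$

Let $\Xi$ be the character of the induction of $\Sigma$ to $\prod_vK_v$. Decomposing $\mathcal A$ according to Weil's description of vector bundles, we get
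$$nN_1(R)=\sum_{0\le\deg E<n}\frac1{|\mathrm{Aut}\,E|}\sum_{\alpha\in\mathrm{Aut}\,E}\Xi(\alpha).\tag{5.1}$$
Only finitely many $E$ contribute a nonzero term.

If $\Xi(\alpha)\ne0$, then $\alpha$ is conjugate into $J$ at $\infty$. Its characteristic polynomial has constant coefficients, so it equals $(T-z)^n$ for some $z\in\mathbb F_q^\times$. Thus $\alpha=z(1+\theta)$ with $\theta$ nilpotent.

The sum over $z$ vanishes if $R$ is not balanced. If $R$ is balanced, the inner sum in (5.1) equals $(q-1)\sum_\theta\prod_v\varphi_v(\theta)$.

The terms of (5.1) are invariant under twisting by $\mathcal O(\infty)$. In sufficiently negative degree, none of the contributing bundles has a section. Hence the coefficients of $(q-1)\Omega^C(\varphi;t)$ are eventually periodic, with mean $N_1(R)$. ∎

### 5.3. Proof of the formula

**Theorem 5.3.** *Assume* (H), *and let $R$ be balanced. Then*
$$N_1(R)=\sum_{\lambda\vdash n}\gamma_\lambda(q)\prod_iA_{\lambda_i}\prod_{v\in S\setminus\{\infty\}}[\varphi_{R_v}]_\lambda,\tag{5.2}$$
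*and this number is the coefficient described in Theorem 1.2.*

*Proof.* By Proposition 3.1,
$$\Omega^C(\varphi;t)=\sum_\lambda\Big(\Omega^{\mathbb P^1}_\lambda(t)\,c_\lambda(\varphi_\infty;t)\Big)\,\frac{\Omega^C_\lambda(t)}{\Omega^{\mathbb P^1}_\lambda(t)}\prod_{v\ne\infty}c_\lambda(\varphi_v;t^{\deg v}).$$
Multiply by $(q-1)(1-t)$ and pass to the limit. Propositions 5.2, 5.1, 3.2 and 3.1 give (5.2).

Now consider the ring homomorphism defined by
$$H_h\longmapsto A_h\prod_{v\in S\setminus\{\infty\}}\Big(\sum_{\operatorname{rk}R'=h}\mathrm{pl}_v(R')\,y_v^{R'}\Big).$$
By Lemma 4.2, the right side of (5.2) is the coefficient of $\prod_vy_v^{R_v}$ in the image of (2.1). The homomorphism sends $\mathcal H(-u)$ to $\Phi(u)$. By (c), it sends $e_j$ to $B_j$. ∎

**Corollary 5.4.** *Let $C=\mathbb P^1$ and $S=\{0,\infty\}$. Let $R$ be balanced and satisfy* (H), *with $R_0$ unipotent of Jordan type $\nu$. Then*
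$$N_k(R)=\sum_{\mathrm{sh}(D)=\nu}q^{k\cdot\mathtt{area}(D)}.$$
*In particular, on $\mathbb A^1$ the count is zero if $m<n$. If $m>n$, it is the area generating function of the $(n,m-n)$-Dyck paths, evaluated at $q^k$.*

*Proof.* Here $A_h=1$, and only unipotent types occur as summands of $R_0$. Identify the symbol of the type $\nu$ with $e_\nu$. By (4.1), $\Phi(u)$ becomes $\mathcal H(-u)$, so $B_j=e_j$. For the last claims take $\nu=(1^n)$ and replace $d_i$ by $d_i-(i-1)$. ∎

**Remark 5.5.** For $m=1$ the corollary gives one local system if $\nu=(n)$, and none otherwise. This agrees with the rigidity of Kloosterman sheaves [Ka]. In arbitrary genus, with $n=2$, $m=1$ and $S=\{\infty\}$, Theorem 5.3 gives
$$N_1(R)=\frac{P(1)\,\big(P(q)-P(1)\big)}{q-1}.$$

## 6. The Lefschetz property

It remains to follow (5.2) under extension of the ground field. Two difficulties arise. Frobenius permutes the points of $S$ and the constituents of $R$, and the formula has denominators.

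Call a function of $k$ **admissible** if it has the form $L(k)/\Delta(q^k)$, where $L$ is a Lefschetz function and $\Delta(Q)$ is a product of factors $1-Q^a$. Admissible functions form a ring.

**Lemma 6.1.**

1. *Let $\phi$ be a permutation of a finite set $\mathcal I$, and let $g_i\in\mathcal B$, for $i\in\mathcal I$, be constant on its orbits. Then the function $k\mapsto\prod_Og_O(q^{k|O|})$ is admissible, where $O$ runs over the orbits of $\phi^k$.*
2. *An integer-valued admissible function is a Lefschetz function.*

*Proof.* (1) The product is multiplicative in $\mathcal I$ and in $g$. So we may assume that $\phi$ is a single cycle, and that $g$ is either a Laurent polynomial or $(1-Q^a)^{-1}$.

In the first case, choose a graded super vector space $V$ with graded superdimension $g$. The product is the graded supertrace of $\phi^k$ on $V^{\otimes\mathcal I}$ at $Q=q^k$, which is a Lefschetz function.

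In the second case, the product is the graded trace of $\phi^k$ on the polynomial ring in variables indexed by $\mathcal I$, each of degree $a$. After multiplication by $\prod_{j=1}^{|\mathcal I|}(1-Q^{aj})$, it becomes the graded trace on the finite-dimensional coinvariant algebra.

(2) The Hadamard quotient theorem [vdP] says that an integer-valued quotient of two linear recurrence sequences is a linear recurrence sequence. So our function agrees, for large $k$, with an element $N$ of the group ring $\mathbb C[k][\mathbb C^\times]$. This element satisfies $\Delta(Q)N=L$, where $Q$ is the class of $q$.

The group ring is free over $\mathbb C[Q^{\pm1}]$, with a basis given by the powers of $k$ times coset representatives of $q^{\mathbb Z}$. The polynomial $\Delta$ has integer coefficients and leading coefficient $\pm1$. Dividing in each coordinate shows that $N$ does not involve the variable $k$ and has integer coefficients. It also shows that $N$ involves only the Weil numbers of $L$ times powers of $q$.

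The identity $\Delta(q^k)N(k)=L(k)$ holds for every $k\ge1$. So $N$ agrees with our function for all $k$. ∎

**Theorem 6.2.** *Under* (H), *both $N_k(R)$ and $N_k(R)/|\mathrm{Pic}^0_C(\mathbb F_{q^k})|$ are Lefschetz functions of $k$.*

*Proof.* We may assume that $R$ is balanced. Apply (5.2) over $\mathbb F_{q^k}$, and fix $\lambda$. The factor $\gamma_\lambda(q^k)$ is admissible by §2.2.

Write $P(z)=\prod_i(1-\alpha_iz)$. Then $A_h$ becomes $\prod_{j<h}\prod_i(1-\alpha_i^kq^{jk})$. This is a Lefschetz function. So is its quotient by the factor $j=0$, and that factor is $|\mathrm{Pic}^0_C(\mathbb F_{q^k})|$.

For the local factors, let $Y$ be the finite set of families of isomorphism classes $(R_{x,i})$ with
$$\operatorname{rk}R_{x,i}=\lambda_i,\qquad\bigoplus_iR_{x,i}\cong R_x,$$
where $x$ runs over the geometric points of $S\setminus\{\infty\}$. Frobenius permutes $Y$. By Lemma 4.2, the product of the local factors is a sum of weights $w_k(y)$ over the $y\in Y$ fixed by its $k$-th power.

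By (4.2),
$$w_k(y)=q^{\frac k2\sum_{x,i}a(R_{x,i})}\ \prod_OG_{\lambda_i}(q^{k|O|})\ \prod_{O'}\frac{\mathrm{pl}_{\nu_\tau}(q^{k|O'|})}{G_{|\nu_\tau|}(q^{k|O'|})}.$$
Here $O$ runs over the orbits of the $k$-th power of Frobenius on the pairs $(x,i)$. Similarly, $O'$ runs over its orbits on the triples $(x,i,\tau)$, where $\tau$ is an irreducible constituent of $R_{x,i}$.

Suppose that $y$ has a Frobenius orbit of size $s$. By Lemma 6.1(1), applied over $\mathbb F_{q^s}$, we have
$$w_k(y)=\frac{\sum_\alpha n_\alpha\alpha^{k/s}}{\Delta(q^k)}\qquad\text{for }s\mid k.$$
Now $\sum_{\eta^s=\alpha}\eta^k$ equals $s\alpha^{k/s}$ if $s\mid k$, and zero otherwise. So the total contribution of the orbit of $y$ is admissible. This proves that both functions in the theorem are admissible.

By Lemma 6.1(2), it suffices to check that both are integer-valued. This is clear for $N_k(R)$. For the quotient, note that the everywhere unramified rank one local systems fixed by the $k$-th power of Frobenius form a group of order $|\mathrm{Pic}^0_C(\mathbb F_{q^k})|$. This group acts by tensor product on the set being counted.

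The action is free. A local system with a nontrivial self-twist of this kind is induced from a nontrivial étale cover, so its monodromy at $\infty$ is reducible. This contradicts (H). ∎
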